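# A short proof of the multiplicativity of the dual semicanonical basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geiss, Leclerc and Schröer showed that $\rho_{Z_1}\rho_{Z_2}=\rho_Z$ in the dual semicanonical basis whenever $Z=\overline{Z_1\oplus Z_2}$ is an irreducible component of a nilpotent variety. We derive this from a single integral over a projective space. We also reprove, without tables or computer calculations, their theorem that the canonical and semicanonical bases agree exactly in types $\mathbb A_n$, $n\le 4$. The latter argument yields the open orbit conjecture for all Dynkin quivers.

## 1. Introduction

**1.1.** Let $Q$ be a finite quiver without loops, and let $\mathfrak n$ be the positive part of the associated symmetric Kac-Moody algebra. Denote by $\Lambda$ the preprojective algebra of $Q$, and by $\Lambda_V$ the variety of nilpotent $\Lambda$-module structures on a graded space $V$. Lusztig [Lu3] attached to the irreducible components $Z$ of these varieties a basis of $U(\mathfrak n)$, called semicanonical. We write $\mathcal S^*=\{\rho_Z\}$ for the dual basis.

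For two components $Z_1$ and $Z_2$, let $Z_1\oplus Z_2$ be the set of modules isomorphic to $X_1\oplus X_2$ with $X_1\in Z_1$ and $X_2\in Z_2$. The main theorem of [GLS1] reads as follows.

**Theorem 1.1.** *Let $Z_1\subseteq\Lambda_{V_1}$ and $Z_2\subseteq\Lambda_{V_2}$ be irreducible components. Assume that $Z=\overline{Z_1\oplus Z_2}$ is an irreducible component of $\Lambda_{V_1\oplus V_2}$. Then $\rho_{Z_1}\rho_{Z_2}=\rho_Z$.*

**1.2.** The proof in [GLS1] stratifies the variety of composition series of a direct sum, and fibres each stratum over a product of two such varieties. The shortest later argument we know lets $\mathbb C^*$ rescale one summand. It identifies the fixed composition series with shuffles and applies Białynicki-Birula's fixed point theorem; see [GLS4, §4] and [G, §5]. This use of rescaling goes back at least to Riedtmann [R].

We keep the rescaling, but apply it to one simple submodule at a time. These submodules form a projective space, and the unwanted part of it splits in coordinates into pieces with a factor $\mathbb C^*$. Varieties of composition series, shuffles, and fibration or fixed point theorems are then unnecessary. The complete proof is Section 3.

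**1.3.** Suppose now that $Q$ is a Dynkin quiver. Let $\mathcal B^*=\{b_Z^*\}$ be the dual canonical basis, specialized at $q=1$. The principal application of Theorem 1.1 in [GLS1] is the following comparison.

**Theorem 1.2.** *We have $\mathcal S^*=\mathcal B^*$ if and only if $Q$ has type $\mathbb A_n$ with $n\le4$.*

For $\mathbb A_4$, the original proof treats 40 indecomposable modules and matches two graphs with 330 edges, one of them found by computer. Today one can instead combine the cluster structure of [GLS2] with the monoidal categorification theorems of [KKKO, Q]. The converse was deduced from Leclerc's imaginary vectors [Le] and the theory of tubular algebras.

We use none of these results. The converse will come from counting the eigenlines of a $2\times2$ matrix, and the equality of the bases from the next theorem.

**Theorem 1.3.** *Let $Q$ be a Dynkin quiver. If the component $Z$ contains a dense orbit, then $b_Z^*=\rho_Z$.*

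This is the Dynkin case of the open orbit conjecture [GLS3, Conjecture 18.1]. It is known when $\rho_Z$ is a cluster monomial [KKKO, Q]. We have not found the general statement proved elsewhere.

**1.4.** The proof of Theorem 1.3 borrows several ideas. Dimensions of homomorphism spaces are expressed as maxima of linear forms over subobjects in [BKT] and [F]. Cluster monomials are recognized by their Newton polytopes in [C] and [P]. Lemma 5.2 combines the induction of [KSa, Lu3] with the description of components by generic presentations [Pl]. The examples in Section 7 are known from [KSa, Le], and Baumann [B] studied them by expanding monomials in the canonical basis. We only contribute a short verification of them.

**1.5.** Section 2 fixes notation, and Section 3 proves Theorem 1.1. The remaining sections concern the canonical basis. Sections 4 and 5 show how to distinguish modules by their flags. Section 6 deduces Theorem 1.3 and one half of Theorem 1.2, and Section 7 gives the other half. We do not revisit the classification of components in type $\mathbb A_5$ given in the last part of [GLS1].

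**1.6.** We work over $\mathbb C$. Modules are finite-dimensional and nilpotent. We write $\hom$ and $\operatorname{ext}$ for the dimensions of $\operatorname{Hom}_\Lambda$ and $\operatorname{Ext}^1_\Lambda$. A module $X$ is *rigid* if $\operatorname{ext}(X,X)=0$.

## 2. Semicanonical bases

**2.1.** Let $I$ be the vertex set of $Q$. The arrows $h:s(h)\to e(h)$ of the double quiver come in opposite pairs $h,h^*$. Put $\varepsilon(h)=1$ if $h$ belongs to $Q$, and $\varepsilon(h)=-1$ otherwise. A $\Lambda$-module is an $I$-graded space $X$ with maps $X_h:X_{s(h)}\to X_{e(h)}$ satisfying
$$\sum_h\varepsilon(h)X_{h^*}X_h=0 .$$
The simple module at the vertex $i$ is denoted by $S_i$. The orbits of $G_V=\prod_i\mathrm{GL}(V_i)$ on $\Lambda_V$ are the isomorphism classes.

**2.2.** For a constructible function $\varphi$, set $\int\varphi=\sum_c c\,\chi(\varphi^{-1}(c))$, where $\chi$ is the Euler characteristic with compact support. Lusztig [Lu2, Lu3] identifies $U(\mathfrak n)$ with an algebra $\mathcal M$ of invariant constructible functions on the varieties $\Lambda_V$. Its unit is the characteristic function of the zero module. Right multiplication by a Chevalley generator is given by
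$$(fe_i)(X)=\int_{L\in\mathbb P(\operatorname{soc}_iX)}f(X/L), \tag{1}$$
where $\operatorname{soc}_iX$ is the sum of the submodules isomorphic to $S_i$.

Each $f\in\mathcal M$ is constant on a dense open subset of a component $Z$, and $\rho_Z(f)$ is this generic value. The forms $\rho_Z$ are a basis of the graded dual $\mathcal M^*$ [Lu3]. The product of $\mathcal M^*$ is dual to the algebra homomorphism
$$\Delta:\mathcal M\to\mathcal M\otimes\mathcal M,\qquad e_i\mapsto e_i\otimes1+1\otimes e_i .$$
We regard elements of $\mathcal M\otimes\mathcal M$ as functions on pairs of modules.

## 3. Comultiplication and the proof of Theorem 1.1

**3.1.** We first evaluate elements of $\mathcal M$ on direct sums.

**Lemma 3.1.** *For all $f\in\mathcal M$ and all modules $X,Y$, we have $f(X\oplus Y)=(\Delta f)(X,Y)$.*

*Proof.* The identity is linear in $f$ and holds for $f=1$. We assume it for $f$ and prove it for $fe_i$. Put $A=\operatorname{soc}_iX$ and $B=\operatorname{soc}_iY$. By (1), we must integrate $f((X\oplus Y)/L)$ over the lines $L\subseteq A\oplus B$.

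Choose bases of $A$ and $B$. A line lying in neither $A$ nor $B$ is uniquely of the form $\mathbb C(a+tb)$, where $t\in\mathbb C^*$ and both $a\in A$ and $b\in B$ have first nonzero coordinate $1$. The positions of these two coordinates partition such lines into locally closed sets $\mathbb C^r\times\mathbb C^*$, with last coordinate $t$.

The automorphism $\mathrm{id}_X\oplus t\,\mathrm{id}_Y$ sends $a+b$ to $a+tb$, so the integrand does not depend on $t$. Its level sets on each piece have the form $C\times\mathbb C^*$, and their Euler characteristic is $0$. Only the lines in $A$ and in $B$ contribute, and therefore
$$
\begin{aligned}
(fe_i)(X\oplus Y)&=\int_{L\in\mathbb P(A)}(\Delta f)(X/L,Y)+\int_{L\in\mathbb P(B)}(\Delta f)(X,Y/L)\\
&=\big(\Delta f\cdot(e_i\otimes1+1\otimes e_i)\big)(X,Y)=\Delta(fe_i)(X,Y).\qquad\square
\end{aligned}
$$

**3.2.** *Proof of Theorem 1.1.* Let $f\in\mathcal M$. The closure $D$ of $\{X\in Z\mid f(X)\ne\rho_Z(f)\}$ is a proper closed subset of $Z$, stable under isomorphism. Since $Z_1\oplus Z_2$ is dense in $Z$, the open condition $X_1\oplus X_2\notin D$ holds somewhere on the irreducible variety $Z_1\times Z_2$. Hence, for a generic pair $(X_1,X_2)$,
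$$\rho_Z(f)=f(X_1\oplus X_2)=(\Delta f)(X_1,X_2)=(\rho_{Z_1}\otimes\rho_{Z_2})(\Delta f)=(\rho_{Z_1}\rho_{Z_2})(f).\qquad\square$$

## 4. Flags and extensions

From now on $Q$ is a Dynkin quiver, so $\Lambda$ is finite-dimensional.

**4.1.** We recall a complex from [CB]. For modules $X,Y$, put
$$C^0(X,Y)=C^2(X,Y)=\bigoplus_i\operatorname{Hom}_{\mathbb C}(X_i,Y_i),\qquad C^1(X,Y)=\bigoplus_h\operatorname{Hom}_{\mathbb C}(X_{s(h)},Y_{e(h)}).$$
The differentials are
$$(\partial g)_h=Y_hg-gX_h,\qquad \partial u=\sum_h\varepsilon(h)(Y_{h^*}u_h+u_{h^*}X_h).$$
The $1$-cocycles are the off-diagonal blocks of extensions of $X$ by $Y$. Thus $H^0=\operatorname{Hom}_\Lambda(X,Y)$ and $H^1=\operatorname{Ext}^1_\Lambda(X,Y)$. For $g\in C^0(Y,X)$ and $u\in C^1(X,Y)$ we have
$$\operatorname{tr}(g\,\partial u)=-\sum_h\varepsilon(h)\operatorname{tr}\big((\partial g)_{h^*}u_h\big). \tag{2}$$
So $H^2$ is dual to $\operatorname{Hom}_\Lambda(Y,X)$, and we obtain Crawley-Boevey's formula
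$$\hom(X,Y)+\hom(Y,X)-\operatorname{ext}(X,Y)=2\dim C^0-\dim C^1. \tag{3}$$
The right side is symmetric and depends only on dimension vectors. In particular, $\operatorname{ext}$ is symmetric.

**4.2.** Let $\mathbf i\in I^m$ and $\mathbf a\in\mathbb N^m$. A *flag of type* $(\mathbf i,\mathbf a)$ in $X$ is a chain of submodules
$$0=X^0\subseteq X^1\subseteq\dots\subseteq X^m=X$$
such that $X^k/X^{k-1}$ is concentrated at $i_k$ and has dimension $a_k$. Flags in graded spaces are defined in the same way. The Euler characteristic of the variety of these flags in $X$ is the value at $X$ of the monomial
$$d_{\mathbf i,\mathbf a}=e_{i_m}^{(a_m)}\cdots e_{i_1}^{(a_1)},\qquad e_i^{(a)}=e_i^a/a! .$$

Until the end of 5.2, we fix a word $\mathbf i$ which repeats a list of all vertices $\dim\Lambda$ times, and we call $\mathbf a$ the type. The rule $X^k/X^{k-1}=\operatorname{soc}_{i_k}(X/X^{k-1})$ then defines a flag in every module, its *socle flag*. It is characterized by
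$$\operatorname{Hom}_\Lambda(S_{i_k},X/X^k)=0\qquad(1\le k\le m). \tag{4}$$
By (4), socle flags are compatible with direct sums and with restriction to submodules.

**4.3.** Let $X$ and $Y$ be equipped with flags. Define $F^p(X,Y)\subseteq C^p(X,Y)$ by asking that each $X^k$ be sent into $Y^k$ if $p=0$, and into $Y^{k-1}$ if $p=1,2$. For $p=1$ these two conditions are equivalent, because no arrow has both ends at $i_k$.

It follows that $F(X,Y)$ is a subcomplex. Writing maps in bases adapted to the flags, we also see that the annihilator of $F^p(X,Y)$ under the trace pairing is $F^{2-p}(Y,X)$.

**Lemma 4.1.** *Give $X$ its socle flag and $Y$ any flag. Then:*

(a) *every homomorphism $Y\to X$ respects the flags; in particular, the socle flag contains every flag of $X$ termwise;*

(b) *$H^1F(Y,X)$ embeds in $\operatorname{Ext}^1_\Lambda(Y,X)$;*

(c) *$H^2F(X,Y)=0$.*

*Proof.* We claim that if $g\in C^0(Y,X)$ and $\partial g\in F^1(Y,X)$, then $g\in F^0(Y,X)$. Suppose that $g(Y^{k-1})\subseteq X^{k-1}$, and let $v\in Y^k$ have degree $i_k$. For every arrow $h$,
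$$X_hgv=gY_hv+(\partial g)_hv\in X^{k-1}.$$
Hence $gv\in X^k$, and the claim follows by induction on $k$. It gives (a) and (b).

A linear form on $F^2(X,Y)$ can be written $\operatorname{tr}(g\,\cdot)$ with $g\in C^0(Y,X)$. If it kills $\partial F^1(X,Y)$, then $\partial g\in F^1(Y,X)$ by (2). So $g\in F^0(Y,X)$, and the form is zero. This proves (c). $\square$

## 5. Separation of irreducible components

**5.1.** Let $T$ be a rigid module having $\Lambda$ as a direct summand, and give it its socle flag. If $Y$ carries a flag of type $\mathbf a$, the Euler characteristic of the complex $F(T,Y)$ depends only on $\mathbf a$. We call it $\theta(\mathbf a)$. By Lemma 4.1(c),
$$\theta(\mathbf a)=\dim H^0F(T,Y)-\dim H^1F(T,Y). \tag{5}$$

For any module $X$, a basis of $\operatorname{Hom}_\Lambda(T,X)$ gives an exact sequence
$$0\to K\to T^{\oplus\ell}\to X\to0,\qquad \ell=\hom(T,X). \tag{6}$$
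Every homomorphism $T\to X$ lifts to $T^{\oplus \ell}$, and $T$ is rigid, so $\operatorname{ext}(T,K)=0$.

We call the image of the socle flag of $T^{\oplus\ell}$ the *$T$-flag* of $X$, and denote its type by $\mathbf a(X)$. It is the smallest flag of $X$ respected by all homomorphisms $T\to X$.

**Lemma 5.1.**

(a) *If $Y$ has a flag of type $\mathbf a$, then $\theta(\mathbf a)\le\hom(T,Y)$. In case of equality, this flag contains the $T$-flag of $Y$.*

(b) *For every $X$ we have $\theta(\mathbf a(X))=\hom(T,X)$.*

*Proof.* The space $H^0F(T,Y)$ consists of the homomorphisms respecting the flags, so (a) follows from (5).

For (b), give $X$ its $T$-flag and $K$ the induced flag. Then (6) splits as a sequence of graded spaces with flags, so it induces a short exact sequence of complexes $F(T,-)$. In the exact sequence
$$H^1F(T,T^{\oplus\ell})\to H^1F(T,X)\to H^2F(T,K),$$
the outer terms vanish by Lemma 4.1(b) and (c). Now use (5). $\square$

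**5.2.** The type of the $T$-flag distinguishes components.

**Lemma 5.2.** *If $X,Y\in\Lambda_V$ and $\mathbf a(X)=\mathbf a(Y)$, then some irreducible component contains both $X$ and $Y$.*

*Proof.* By Lemma 5.1(b), the sequences (6) for $X$ and $Y$ have the same middle term. The socle flags of their kernels therefore have the same type. Fix a graded space $W$ with a flag of this type. Let $\mathcal K$ be the variety of module structures on $W$ for which this flag is the socle flag.

We build $\mathcal K$ by descending induction on $k$. Given the module $M=W/W^k$, impose the open condition $\operatorname{Hom}_\Lambda(S_{i_k},M)=0$ from (4). The ways of extending $M$ to a module structure on $W/W^{k-1}$ form the kernel of
$$\partial:C^1(M,W^k/W^{k-1})\to C^2(M,W^k/W^{k-1}).$$
This map is onto by (2). Thus $\mathcal K$ arises from a point by taking open subsets and vector bundles, and it is irreducible.

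On the open subset of $\mathcal K$ where $\operatorname{ext}(T,K)=0$, the sum $\hom(T,K)+\hom(K,T)$ is constant by (3). Both terms are upper semicontinuous, so both are constant. The spaces $\operatorname{Hom}_\Lambda(K,T^{\oplus\ell})$ thus form a vector bundle over this subset, and the injective maps $\iota$ form an open subset of the bundle.

Adding the choice of a graded isomorphism $\operatorname{Coker}\iota\cong V$ gives a principal $G_V$-bundle, which is again irreducible. It maps to $\Lambda_V$, and its image contains $X$ and $Y$. $\square$

**5.3.** We can now state the fact on which Theorem 1.3 rests.

**Proposition 5.3.** *Let $R,X_1,\dots,X_r\in\Lambda_V$, with $r\ge1$ and $R$ rigid. Assume that no two of these modules lie in a common irreducible component. Then there are an index $s$ and a type $(\mathbf i,\mathbf a)$ such that $X_s$ has exactly one flag of this type, while $R$ and the $X_t$ with $t\ne s$ have none.*

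*Proof.* By (3),
$$\hom(R,X_1)+\hom(X_1,R)\ge2\hom(R,R).$$
Transposition $(X_h)\mapsto(X_{h^*}^{\,t})$ is an automorphism of $\Lambda_V$ which exchanges the arguments of $\hom$ and reverses flags. It preserves the hypotheses and the conclusion. We may therefore assume that $\hom(R,X_1)\ge\hom(R,R)$.

The module $T=R\oplus\Lambda$ is rigid, since $\operatorname{ext}$ is symmetric. Moreover $\hom(T,X_1)\ge\hom(T,R)$. Among the $X_s$ maximizing $\hom(T,X_s)$, choose one whose $T$-flag minimizes $\sum_k\dim X_s^k$. Put $\mathbf a=\mathbf a(X_s)$.

Consider a flag of type $\mathbf a$ in some $Y\in\{R,X_1,\dots,X_r\}$. Lemma 5.1 gives
$$\hom(T,X_s)=\theta(\mathbf a)\le\hom(T,Y)\le\hom(T,X_s),$$
so this flag contains the $T$-flag of $Y$. In fact the two flags are equal. For $Y=X_t$, this follows from the minimality in the choice of $s$. For $Y=R$, which is a summand of $T$, the $T$-flag contains the socle flag, and Lemma 4.1(a) applies.

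Thus $\mathbf a(Y)=\mathbf a(X_s)$. By Lemma 5.2 we have $Y=X_s$, and the flag is its $T$-flag. $\square$

## 6. Comparison with the canonical basis

**6.1.** Let $E_V$ be the space of representations of $Q$ on $V$. The trace form identifies $T^*E_V$ with the space of representations of the double quiver. For a type $(\mathbf i,\mathbf a)$, let $\widetilde{\mathcal F}$ be the smooth variety of pairs consisting of $y\in E_V$ and a $y$-stable flag of this type. The projection $\pi:\widetilde{\mathcal F}\to E_V$ is proper.

We use the following parts of Lusztig's construction [Lu1, Lu2].

* The components $Z$ of $\Lambda_V$ are the closures of the conormal bundles of the finitely many orbits $\mathcal O_Z\subseteq E_V$. In particular $\dim Z=\dim E_V$.
* The number $b_Z^*(d_{\mathbf i,\mathbf a})$ counts the shifts of $\mathrm{IC}(\mathcal O_Z)$ among the simple summands of $R\pi_*\mathbb C$.
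* Each canonical basis vector $b_Z$ is an integral combination of the monomials $d_{\mathbf i,\mathbf a}$.

The next lemma is Lusztig's bound on singular supports [Lu2, §13]. We recall the argument.

**Lemma 6.1.** *If $b_Z^*(d_{\mathbf i,\mathbf a})\ne0$, then every module in $Z$ has a flag of type $(\mathbf i,\mathbf a)$.*

*Proof.* We have $Z\subseteq SS(\mathrm{IC}(\mathcal O_Z))\subseteq SS(R\pi_*\mathbb C)$. Let $(y,\xi)\in Z$. By the estimate for proper direct images [KSch, Proposition 5.4.4], $\xi$ kills the image of the differential of $\pi$ at some $y$-stable flag. This image contains all elements of $E_V$ preserving the flag. Hence $\xi$ preserves the flag too, as in 4.3. $\square$

**6.2.** *Proof of Theorem 1.3.* Let $R$ have dense orbit in $Z$, so that $\rho_Z$ is evaluation at $R$. Then $\hom(R,R)=\dim G_V-\dim E_V$, and $R$ is rigid by (3). Write
$$b_Z^*=c\rho_Z+\sum_{s=1}^rc_s\rho_{Z_s},$$
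where the $Z_s\ne Z$ are distinct and all $c_s\neq0$. The homogeneous parts of $\mathcal M$ are finite-dimensional. So we can choose $X_s\in Z_s$, lying in no other component, such that $\rho_{Z_s}$ is evaluation at $X_s$.

If $r\ge1$, evaluate both sides on the monomial $d_{\mathbf i,\mathbf a}$ given by Proposition 5.3. The left side is $0$ by Lemma 6.1, and the right side is $c_s$. This contradiction shows that $b_Z^*=c\rho_Z$.

By Lemma 4.1(a), the socle flag of $R$ is the only flag of its type. Evaluating on the corresponding monomial gives $c\in\mathbb N$. Evaluating on $b_Z$ gives $1=c\,b_Z(R)$ with $b_Z(R)\in\mathbb Z$. Hence $c=1$. $\square$

**6.3.** In type $\mathbb A_n$ with $n\le4$, the algebra $\Lambda$ has finitely many indecomposable modules [DR]. Each $\Lambda_V$ then has finitely many orbits, so every component contains a dense one. Theorem 1.3 gives $\mathcal S^*=\mathcal B^*$.

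## 7. Cases $\mathbb D_4$ and $\mathbb A_5$: end of the proof of Theorem 1.2

**7.1.** Every remaining Dynkin diagram contains $\mathbb D_4$ or $\mathbb A_5$, and we take $V$ supported on this subdiagram. Neither basis depends on the orientation, so we may use
$$0\to i\quad(i=1,2,3)\qquad\text{or}\qquad 1\leftarrow2\to3\leftarrow4\to5 .$$
Let $J$ be the set of sources, that is, $\{0\}$ or $\{2,4\}$. Below, $j$ denotes a source, $i$ denotes a sink, and $n_i$ is the number of arrows ending at $i$. Take two-dimensional spaces $U_j$ and $K_j$, and put
$$V_j=U_j\oplus K_j,\qquad V_i=\bigoplus_{j\to i}U_j .$$
Let $y\in E_V$ consist of the maps $V_j\twoheadrightarrow U_j\hookrightarrow V_i$. Let $\mathcal O$ be its orbit, and $Z$ the corresponding component. Consider the monomial
$$d=\Big(\prod_je_j\Big)\Big(\prod_ie_i^{(n_i)}\Big)\Big(\prod_je_j^{(2)}\Big)\Big(\prod_ie_i^{(n_i)}\Big)\Big(\prod_je_j\Big).$$

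A flag of this type consists of subspaces $L_j\subset H_j\subset V_j$ of dimensions $1$ and $3$, and subspaces $W_i\subset V_i$ of dimension $n_i$. It is stable under an arrow $j\to i$ if this arrow kills $L_j$ and maps $H_j$ into $W_i$. It is stable under the opposite arrow if that arrow maps $W_i$ into $L_j$ and $V_i$ into $H_j$.

**Lemma 7.1.** *We have $b_Z^*(d)\le1$ and $\rho_Z(d)=2$.*

*Proof.* Each source has a neighbour with $n_i=1$. The $y$-stable flags are therefore given by arbitrary lines $l_j\subset U_j$ and $L_j\subset K_j$, with $H_j=l_j\oplus K_j$ and $W_i=\bigoplus_{j\to i}l_j$. So
$$\pi^{-1}(y)\cong(\mathbb P^1)^{2|J|}.$$

The variety $\widetilde{\mathcal F}$ is a vector bundle of rank $\sum_{j\to i}4n_i=12|J|$ over a flag variety of dimension $8|J|$. The orbit $\mathcal O$ is open in a vector bundle of the same rank over $\prod_j\mathrm{Gr}(2,V_j)$, where the base records the kernels. Hence $\dim\widetilde{\mathcal F}-\dim\mathcal O=4|J|$.

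A summand $\mathrm{IC}(\mathcal O)[k]$ of $R\pi_*\mathbb C[\dim\widetilde{\mathcal F}]$ thus contributes a line to $H^{4|J|-k}(\pi^{-1}(y))$. This forces $k\ge0$. The complex is self-dual, so $k=0$. Since $H^{4|J|}(\pi^{-1}(y))$ is one-dimensional, $b_Z^*(d)\le1$.

Now let $\xi$ be conormal to $\mathcal O$ at $y$, with components $\xi_{ji}:V_i\to V_j$. The preprojective relations say that $\xi_{ji}$ has image in $K_j$, and that $\sum_i\xi_{ji}|_{U_j}=0$. In type $\mathbb D_4$, therefore, $\xi$ amounts to two arbitrary maps $U_0\to K_0$. In type $\mathbb A_5$, it amounts to four arbitrary maps $U_j\to K_{j'}$, with $j,j'\in J$.

A $y$-stable flag is $\xi$-stable exactly when each of these maps sends the chosen line of its source into the chosen line of its target. For generic $\xi$ the maps are invertible, and they connect the planes in a single cycle. One line then determines all the others. It must be an eigenline of the generic automorphism obtained by going round the cycle. There are two such lines, so $\rho_Z(d)=2$. $\square$

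**7.2.** It remains to exclude that the bases agree after relabelling. Suppose that $b^*_{Z'}=\rho_{\sigma(Z')}$ for a permutation $\sigma$ of the components of $\Lambda_V$. Let $Z_1,\dots,Z_r$ be the components moved by $\sigma$. Lemma 7.1 gives $r\ge1$. The component $E_V$ has a dense orbit, so it is fixed by Theorem 1.3.

Apply Proposition 5.3 to a point $R$ of this dense orbit and to generic points $X_t\in Z_t$. We obtain $s$ and $(\mathbf i,\mathbf a)$ with $\rho_{Z_s}(d_{\mathbf i,\mathbf a})=1$. By Lemma 6.1, $b^*_{Z_t}(d_{\mathbf i,\mathbf a})=0$ for all $t\ne s$. But $\rho_{Z_s}=b^*_{Z_t}$ for some $t\ne s$, a contradiction. Hence $\mathcal S^*\ne\mathcal B^*$, and Theorem 1.2 is proved. $\square$

## References

[B] P. Baumann, *The canonical basis and the quantum Frobenius morphism*, arXiv:1201.0303.

[BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković-Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).

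[C] P. Cao, *Newton polytopes in cluster algebras and τ-tilting theory*, arXiv:2602.07929.

[CB] W. Crawley-Boevey, *On the exceptional fibres of Kleinian singularities*, Amer. J. Math. 122 (2000).

[DR] V. Dlab, C. M. Ringel, *The module theoretical approach to quasi-hereditary algebras*, LMS Lecture Note Ser. 168 (1992).

[F] J. Fei, *Tropical F-polynomials and general presentations*, J. London Math. Soc. 107 (2023).

[G] C. Geiss, *Quivers with relations for symmetrizable Cartan matrices and algebraic Lie theory*, arXiv:1803.11398.

[GLS1] C. Geiss, B. Leclerc, J. Schröer, *Semicanonical bases and preprojective algebras*, Ann. Sci. École Norm. Sup. 38 (2005).

[GLS2] C. Geiss, B. Leclerc, J. Schröer, *Rigid modules over preprojective algebras*, Invent. Math. 165 (2006).

[GLS3] C. Geiss, B. Leclerc, J. Schröer, *Kac-Moody groups and cluster algebras*, Adv. Math. 228 (2011).

[GLS4] C. Geiss, B. Leclerc, J. Schröer, *Quivers with relations for symmetrizable Cartan matrices III: Convolution algebras*, Represent. Theory 20 (2016).

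[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Monoidal categorification of cluster algebras*, J. Amer. Math. Soc. 31 (2018).

[KSa] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997).

[KSch] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[Le] B. Leclerc, *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups 8 (2003).

[Lu1] G. Lusztig, *Canonical bases arising from quantized enveloping algebras*, J. Amer. Math. Soc. 3 (1990).

[Lu2] G. Lusztig, *Quivers, perverse sheaves, and quantized enveloping algebras*, J. Amer. Math. Soc. 4 (1991).

[Lu3] G. Lusztig, *Semicanonical bases arising from enveloping algebras*, Adv. Math. 151 (2000).

[P] *Pointed bases for infinite rank cluster algebras and monoidal categorifications*, arXiv:2612.22945.

[Pl] P.-G. Plamondon, *Generic bases for cluster algebras from the cluster category*, Int. Math. Res. Not. (2013).

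[Q] F. Qin, *Triangular bases in quantum cluster algebras and monoidal categorification conjectures*, Duke Math. J. 166 (2017).

[R] C. Riedtmann, *Lie algebras generated by indecomposables*, J. Algebra 170 (1994).
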